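\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{xcolor}
\usepackage[a4paper, left=2.5cm, right=2.5cm]{geometry}
\usepackage[colorlinks,breaklinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\defn}[1]{\emph{\color{blue}#1}}
\newcommand{\floor}[1]{\left\lfloor {#1} \right\rfloor}
\newcommand{\set}[2]{\left\{#1\,\middle|\,#2\right\}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\DeclareMathOperator{\nb}{nb}
\DeclareMathOperator{\pol}{p}
\DeclareMathOperator{\sign}{sign}

\title{Many order ideals and many neighborly polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

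\begin{document}

\begin{abstract}
We prove that, for all $d\ge 2$ and $n\ge d+3$, the number of labeled combinatorial types of simplicial neighborly $d$-polytopes with $n$ vertices is $\binom{n}{d}^{\Theta(d(n-d))}$, with absolute implied constants. Thus the Goodman--Pollack--Alon bound for the number of all polytopes is attained, up to a constant factor in the exponent, in every range of the parameters, and already by neighborly polytopes. In particular there are $2^{\Theta(n^3)}$ simplicial polytopes with $n$ vertices. In fixed dimension $d=2r$ we obtain $(n!)^{r^2-3r+3-o(1)}$ neighborly polytopes, where the best known exponent was $r$. The construction assigns a neighborly oriented matroid to each order ideal of partitions in a box, and realizes it whenever the ideal is defined by a weight threshold.
\end{abstract}

\maketitle

\section{Introduction}

A $d$-polytope is \defn{neighborly} if every set of at most $\floor{d/2}$ vertices forms a face. By the Upper Bound Theorem~\cite{McM70}, the simplicial neighborly polytopes are those with the most faces for their dimension and number of vertices. In even dimension the condition is very restrictive: every $d+2$ vertices must have a Radon partition into two halves of equal size. Cyclic polytopes were the only even-dimensional examples known until Gr\"unbaum found another one in 1967~\cite[Section~7.2]{Gru03}. How many there are, and how their number compares with that of all polytopes, has been studied ever since.

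Let \defn{$\pol(n,d)$} be the number of combinatorial types of $d$-polytopes with $n$ labeled vertices, and let \defn{$\nb(n,d)$} be the number of those that are simplicial and neighborly. Goodman and Pollack~\cite{GP86} and Alon~\cite{Alo86} bounded these numbers from above by counting sign patterns of determinants. Their method gives $\pol(n,d)\le (n!)^{d^2+o(1)}$ for fixed~$d$, and $\pol(n,d)\le\binom nd^{O(d(n-d))}$ in general.

The known constructions stay far below this. For fixed $d$, Barnette~\cite{Bar81} found exponentially many unlabeled neighborly polytopes and Shemer~\cite{She82} superexponentially many. Padrol~\cite{Pad13} proved $\nb(n,d)\ge (n!)^{\floor{d/2}-o(1)}$. Padrol, Philippe and Santos~\cite{PPS}, whose paper is our starting point, then obtained $(n!)^{d-2-o(1)}$ simplicial polytopes from regular triangulations of Padrol's polytopes. These are neighborly when $d$ is odd. For even $d$ they observe that their method cannot give more neighborly polytopes than~\cite{Pad13}, since an odd-dimensional polytope has at most one triangulation with the required skeleton. All these exponents are linear in $d$, while that of the upper bound is quadratic. When $d$ grows with $n$ the gap is wider still: the logarithm of Padrol's bound is $O(d(n-d)\log n)$, which for $d=n/2$ is $O(n^2\log n)$, against an upper bound of order $n^3$.

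Our main result is that the upper bound has the right order in all cases, even for neighborly polytopes.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that, for all $d\ge 2$ and $n\ge d+3$,
\[
\binom nd^{c\,d(n-d)}\ \le\ \nb(n,d)\ \le\ \pol(n,d)\ \le\ \binom nd^{9\,d(n-d)}.
\]
In particular, summing over all dimensions, the number of simplicial polytopes with $n$ vertices and the number of simplicial neighborly polytopes with $n$ vertices are both $2^{\Theta(n^3)}$.
\end{theorem}

The new part is the lower bound. Dividing by $n!$ shows that the same estimate holds for unlabeled types once $\min(d,n-d)$ exceeds an absolute constant. Kalai~\cite[Section~6.3]{Kal88} conjectured that, on a logarithmic scale, there are as many neighborly spheres as simplicial spheres. Theorem~\ref{thm:main} shows that for polytopes this holds up to an absolute constant factor. (A cubic exponent can also be extracted from Lawrence's construction~\cite[Section~6.6]{Zie95}, but only for non-simplicial polytopes.)

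We make no attempt to optimize $c$. When the dimension or the corank is small compared to $n$, the construction gives good explicit constants.

\begin{theorem}\label{thm:explicit}
Let $r=\floor{d/2}$ and $b=n-d-1$, and assume that $r,b\ge 3$.
\begin{enumerate}
\item[(i)] If $n/d\to\infty$, then $\nb(n,d)\ge b!\,(n/d)^{(1-o(1))(r-1)(r-2)n}$. In particular, for fixed $d$,
\[
\nb(n,d)\ge (n!)^{r^2-3r+3-o(1)}.
\]
\item[(ii)] If $n/b\to\infty$, then $\nb(n,d)\ge (n/b)^{(1-o(1))\binom{b-1}{2}n}$.
\end{enumerate}
\end{theorem}

For $d=8,10,12,20$ the exponents of $n!$ in (i) are $7,13,21,73$, whereas those of~\cite{Pad13} are $4,5,6,10$. For fixed $d$, part (i) improves on~\cite{Pad13,PPS} when $d\ge 8$ is even or $d\ge 11$ is odd. It gives nothing new in the remaining dimensions. We do not determine the leading constants: the ratio between the logarithms of the upper bound in Lemma~\ref{lem:upper} and of our lower bound tends to $4$ in~(i) as $d\to\infty$, and to $2$ in~(ii) as $b\to\infty$.

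\medskip

The constructions of Shemer and Padrol are iterative, and add one or two vertices at a time in lexicographic position. We instead write down the whole oriented matroid at once. The key observation is the following. Suppose that the orientation of each simplex $x_0<x_1<\dots<x_{2r}$ depends only on the entries $x_1,x_3,\dots,x_{2r-1}$ in odd positions. Then all Radon partitions are balanced, whatever this dependence is. If the dependence is monotone, that is, given by an order ideal, we get an oriented matroid. If moreover the ideal is defined by an inequality $f_1(x_1)+f_3(x_3)+\dots+f_{2r-1}(x_{2r-1})<0$ with increasing $f_j$, this oriented matroid is realized by a projection of a cyclic polytope. So the problem reduces to counting such \emph{threshold ideals}.

Using all order ideals, we obtain far more neighborly oriented matroids than the $2^{\Omega(n\log n)}$ constructed in fixed rank in~\cite{Pad13}.

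\begin{theorem}\label{thm:matroids}
For $r,b\ge1$ there are at least $2^{\binom{r+b}{r}/(rb+1)-1}$ neighborly oriented matroids of rank $2r+1$ on $n=2r+1+b$ labeled elements. For fixed $r\ge 2$ this is $2^{\Omega(n^{r-1})}$. If $r,b\ge 3$ and $n\to\infty$, then almost all neighborly oriented matroids with these parameters are non-realizable.
\end{theorem}

Several ingredients have classical precedents. Order ideals of the poset that we use index Kalai's squeezed spheres~\cite{Kal88} and the neighborly spheres of Novik and Zheng~\cite{NZ}; see Remark~\ref{rmk:squeezed}. Projecting a cyclic polytope with rapidly growing coordinates from a well-chosen point goes back to Billera and Lee~\cite{BL81}. Determinants with one dominant term realize the unions of Lawrence and Weinberg~\cite{LW81}. Finally, placing most of the data independently with respect to a small fixed frame is the idea behind the lower bounds for order types in~\cite{GP86,Alo86}.

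\section{Definitions and notation}

Our references for polytopes and oriented matroids are~\cite{Zie95} and~\cite{BLSWZ}. Logarithms are natural, and elements are labeled by $E=\{0,1,\dots,n-1\}$.

Vectors $v_0,\dots,v_{n-1}\in\RR^{d+1}$ are in \defn{general position} if any $d+1$ of them form a basis. Their \defn{chirotope} is the alternating map $\chi(x_0,\dots,x_d)=\sign\det(v_{x_0},\dots,v_{x_d})$. The chirotope of points $p_x\in\RR^d$ is that of the vectors $(1,p_x)$. An oriented matroid is identified with a pair $\pm\chi$ of abstract chirotopes, and it is \defn{realizable} if it comes from vectors in this way. For a $(d+1)$-subset $X\subseteq E$, we write $\chi(X)$ for the value of $\chi$ on the increasing ordering of $X$.

For $Y=\{y_0<\dots<y_{d+1}\}\subseteq E$, the \defn{circuit} of $\chi$ on $Y$ is the sign vector
\[
\Big((-1)^i\,\chi(Y\setminus\{y_i\})\Big)_{i=0,\dots,d+1},
\]
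taken up to a global sign. For vectors in general position, Cramer's rule shows that these are the signs of the unique linear dependence on $Y$. For points, they describe the Radon partition of $Y$. When $d=2r$, we call $\chi$ \defn{balanced} if every circuit has $r+1$ positive and $r+1$ negative entries. An oriented matroid of rank $2r+1$ with a balanced chirotope is neighborly~\cite[Proposition~3.2]{Stu88}. We recall the argument in the realizable case.

\begin{lemma}\label{lem:balanced}
Let $r\ge1$ and $n\ge 2r+2$. If $v_0,\dots,v_{n-1}\in\RR^{2r+1}$ are in general position and their chirotope is balanced, then suitable positive multiples of them are the $n$ vertices of a simplicial neighborly $2r$-polytope, lying in an affine hyperplane that misses the origin.
\end{lemma}

\begin{proof}
Every nonzero linear dependence agrees in sign with some circuit on the support of that circuit, so it has at least $r+1$ negative coefficients. Let $S\subseteq E$ with $|S|\le r$. It follows that no nontrivial nonnegative combination of the vectors outside $S$ lies in the span of those in $S$. By Gordan's theorem, applied modulo this span, some linear functional vanishes on $S$ and is positive on all other vectors. The functional for $S=\emptyset$ lets us rescale the vectors into an affine hyperplane, and the other functionals show that each such $S$ is the vertex set of a face. The polytope is simplicial by general position.
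\end{proof}

To tell our polytopes apart we use Shemer's rigidity theorem.

\begin{theorem}[{\cite{She82}, \cite[Theorem~4.2]{Stu88}}]\label{thm:rigid}
The labeled combinatorial type of a neighborly polytope of even dimension determines the oriented matroid of its vertices, that is, their chirotope up to a global sign.
\end{theorem}

For $r,b\ge 1$, consider the poset
\[
L(r,b):=\set{\mu\in\ZZ^r}{0\le\mu_1\le\dots\le\mu_r\le b}
\]
with the componentwise order. Its $\binom{r+b}{r}$ elements are the partitions that fit in an $r\times b$ box. An \defn{ideal} is a downward closed subset. A \defn{threshold ideal} is an ideal of the form
\[
I=\set{\mu\in L(r,b)}{F(\mu)<0},\qquad F(\mu):=F_1(\mu_1)+\dots+F_r(\mu_r),
\]
where $F_1,\dots,F_r\colon\{0,\dots,b\}\to\RR$ are strictly increasing. Adding a small positive constant to $F_1$ does not change $I$, so we may assume, when convenient, that $F$ has no zero on $L(r,b)$. An ideal is \defn{anchored} if it contains $(0,\dots,0,b)$. We denote by \defn{$\tau(r,b)$} the number of threshold ideals of $L(r,b)$, and by \defn{$\tau_0(r,b)$} the number of anchored ones.

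\section{Many threshold ideals}

We begin with a symmetry, which will let us treat polytopes with few vertices and polytopes with many vertices by one argument.

\begin{lemma}\label{lem:symmetry}
We have $\tau(r,b)=\tau(b,r)$, and $\tau$ is weakly increasing in each argument.
\end{lemma}

\begin{proof}
Identify $\mu$ with its diagram $\set{(i,s)}{1\le i\le r,\ 1\le s\le\mu_i}$, and give the cell $(i,s)$ the weight $F_i(s)-F_i(s-1)$. These weights are arbitrary positive numbers, and $F(\mu)$ is an arbitrary constant plus the total weight of the diagram. So the threshold ideals are the families of diagrams of weight less than a given real number, for some positive weighting of the cells. The reflection $(i,s)\mapsto(b+1-s,\,r+1-i)$ maps the diagrams of $L(r,b)$ bijectively to those of $L(b,r)$, which proves the equality.

By extending the functions $F_i$, we see that every threshold ideal of $L(r,b)$ is the intersection of $L(r,b)$ with a threshold ideal of $L(r,b+1)$. This gives monotonicity in $b$, and hence in $r$.
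\end{proof}

The next lemma is the main counting step. We fix a small part of the values of the functions $F_i$, and use them as the digits of a ruler in base $q$. The ideal then records the position on this ruler of each of the remaining values of $F_2,\dots,F_r$.

\begin{lemma}\label{lem:ruler}
Let $r\ge 3$, $q\ge 2$ and $m\ge1$ be integers with $m+4(r-1)q\le b$. Then
\[
\tau_0(r,b)\ \ge\ \binom{q^{r-1}+m}{m}^{r-1}\ \ge\ \left(\frac{q^{r-1}}{m}\right)^{(r-1)m}.
\]
\end{lemma}

\begin{proof}
Put $w:=q+2\le 2q$. Inside $\{0,\dots,b\}$ choose disjoint intervals, in the order
\[
A<B_2<\dots<B_r<M<C_2<\dots<C_r,
\]
with $A=\{0,\dots,(r-1)w-1\}$, $|B_i|=|C_i|=q$ and $|M|=m$. There is room for them, as their total size is at most $4(r-1)q+m$. Number the elements of each $B_i$ and each $C_i$ increasingly by $a=0,\dots,q-1$. We consider functions of the following form.
\begin{itemize}
\item $F_1(s)=s-(r-1)w$ for all $s$.
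\item For $2\le i\le r$, the function $F_i$ has value $a\,q^{1-i}$ on element number $a$ of $B_i$, and value $w+a\,q^{1-i}$ on element number $a$ of $C_i$.
\item For $2\le i\le r$, the restriction of $F_i$ to $M$ is any strictly increasing function with values in the open interval $(1,w)$.
\end{itemize}
Since $0\le a\,q^{1-i}<1$, each $F_i$ with $i\ge2$ is strictly increasing on $B_i\cup M\cup C_i$. Extend it to a strictly increasing function on $\{0,\dots,b\}$ with all values less than $w+1$. Let $I$ be the resulting threshold ideal. We have that:

\begin{enumerate}
\item \emph{$I$ is anchored.} For $i\ge 2$ we have $F_i(0)<0$, because $0$ precedes $B_i$. Hence
\[
F(0,\dots,0,b)<-(r-1)w+w+1<0.
\]

\item \emph{For each $j\in\{2,\dots,r\}$, the $q^{r-1}$ numbers
\[
\theta=u-\sum_{i\in\{2,\dots,r\}\setminus\{j\}}a_i\,q^{1-i},\qquad u\in\{2,\dots,q+1\},\quad a_i\in\{0,\dots,q-1\},
\]
are distinct and lie in $(1,w)$.} Indeed, the sum lies in $[0,1)$ and the $a_i$ are digits of its expansion in base $q$. We call these numbers the \emph{$j$-marks}. They do not depend on the values chosen on $M$.

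\item \emph{For each $j\in\{2,\dots,r\}$, each $x\in M$ and each $j$-mark $\theta$, the ideal $I$ determines whether $F_j(x)<\theta$.} With $u$ and $a_i$ as in (2), define $\mu$ as follows. Let $\mu_1=(j-1)w-u$, which lies in $A$. For $1<i<j$ let $\mu_i$ be element number $a_i$ of $B_i$. Let $\mu_j=x$. For $i>j$ let $\mu_i$ be element number $a_i$ of $C_i$. The order of the intervals gives $\mu\in L(r,b)$, and
\[
F(\mu)=\big(-(r-j)w-u\big)+F_j(x)+(r-j)w+\sum_{i\ne1,j}a_i\,q^{1-i}=F_j(x)-\theta .
\]
Thus $F_j(x)<\theta$ if and only if $\mu\in I$.
\end{enumerate}

The $j$-marks cut $(1,w)$ into $q^{r-1}+1$ open intervals. There are $\binom{q^{r-1}+m}{m}$ weakly increasing maps from $M$ to this ordered set of intervals, and each is induced by some strictly increasing choice of $F_j$ on $M$. We can choose such a map independently for each $j=2,\dots,r$. By~(3) different choices give different ideals, and by~(1) these ideals are anchored.
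\end{proof}

\begin{example}
For $r=3$ and $q=10$, the $3$-marks are $1.1,\,1.2,\,\dots,\,11$. To compare $F_3(x)$ with one of them, we use $\mu_1$ to set the units and $\mu_2\in B_2$ to set the tenths. To compare $F_2(x)$ with a $2$-mark, the fractional digit has to come from an entry $\mu_3$ larger than $x$. This is the reason for the second family of intervals $C_i$. Their offset $w$ is cancelled by choosing a smaller $\mu_1$.
\end{example}

Two choices of the parameters in Lemma~\ref{lem:ruler} give the estimates that we need.

\begin{theorem}\label{thm:ideals}
Let $3\le k\le l$.
\begin{enumerate}
\item[(i)] If $k\ge 320$, then $\log \tau(k,l)\ge \frac1{4800}\,k^2\,l\log(2l/k)$.
\item[(ii)] If $l/k\to\infty$, then $\log\tau_0(k,l)\ge(1-o(1))(k-1)(k-2)\,l\log(l/k)$, uniformly in $k$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Let $h=\floor{k/16}\ge 20$, $q=\floor{l/(8h)}$ and $m=\floor{l/2}$, so that $m+4(h-1)q\le l$. Since $l/(8h)\ge 2l/k\ge2$, we have
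\[
q\ge2,\qquad q\ge\sqrt{2l/k},\qquad q\ge l/(16h).
\]
The last inequality gives $m\le 8hq$. Also $8h\le 2^{h/2-2}$ for $h\ge20$. Therefore
\[
q^{h-1}/m\ \ge\ q^{h-2}/(8h)\ \ge\ q^{h/2}.
\]
By Lemmas~\ref{lem:symmetry} and~\ref{lem:ruler}, and using $h-1\ge k/20$ and $m\ge l/3$,
\[
\log\tau(k,l)\ \ge\ \log\tau(h,l)\ \ge\ (h-1)\,m\,\frac h2\log q\ \ge\ \frac{k^2\,l}{4800}\log(2l/k).
\]

(ii) Put $\rho=l/k$, $q=\floor{\rho/\log\rho}$ and $m=l-4(k-1)q$. Then $(1-4/\log\rho)\,l\le m\le l$, and
\[
\log(q^{k-1}/m)\ \ge\ (k-1)\log q-\log\rho-\log k\ =\ (k-2)\log\rho-O(k\log\log\rho).
\]
As $k\le 3(k-2)$, this is $(1-o(1))(k-2)\log\rho$ uniformly in $k$. Now apply Lemma~\ref{lem:ruler}.
\end{proof}

\section{Many neighborly polytopes}

In Section~\ref{sub:construction} we turn ideals into neighborly oriented matroids, and threshold ideals into neighborly polytopes. In Section~\ref{sub:counting} we count them and prove the theorems of the introduction.

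\subsection{The chirotope of an ideal}\label{sub:construction}

Throughout this subsection, $r,b\ge1$ and $n=2r+1+b$. If $X=\{x_0<x_1<\dots<x_{2r}\}\subseteq E$, then the numbers $x_j-j$ increase weakly and lie between $0$ and $b$. Keeping only those with odd $j$, we get
\[
\mu(X):=\big(x_1-1,\ x_3-3,\ \dots,\ x_{2r-1}-(2r-1)\big)\in L(r,b).
\]
Every $\mu\in L(r,b)$ arises in this way: take $x_0=0$, $x_{2i-1}=\mu_i+2i-1$ and $x_{2i}=\mu_i+2i$.

\begin{definition}
For an ideal $I$ of $L(r,b)$, let \defn{$\chi_I$} be the alternating map on $E^{2r+1}$ whose values on increasing tuples are
\[
\chi_I(X)=\begin{cases}-1&\text{if }\mu(X)\in I,\\ +1&\text{if }\mu(X)\notin I.\end{cases}
\]
\end{definition}

Since $X\mapsto\mu(X)$ is surjective, $\chi_I$ determines $I$.

\begin{lemma}\label{lem:pairing}
For every ideal $I$, the map $\chi_I$ is balanced.
\end{lemma}

\begin{proof}
Let $Y=\{y_0<\dots<y_{2r+1}\}$ and $0\le s\le r$. The increasing orderings of $Y\setminus\{y_{2s}\}$ and $Y\setminus\{y_{2s+1}\}$ differ only in position $2s$, where the first has $y_{2s+1}$ and the second has $y_{2s}$. This position is even, so $\chi_I$ has the same value on both sets. Hence $y_{2s}$ and $y_{2s+1}$ have opposite signs in the circuit on $Y$. The $r+1$ pairs $\{y_{2s},y_{2s+1}\}$ partition $Y$.
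\end{proof}

\begin{example}
For $r=1$ and $I=\{0,\dots,s-1\}$, a triple $x_0<x_1<x_2$ is negatively oriented exactly when $x_1\le s$. This is the chirotope of a convex polygon whose vertices are labeled from left to right, with $1,\dots,s$ on the upper boundary and $s+1,\dots,n-2$ on the lower boundary.

For $r=2$, the circuit on $y_0<\dots<y_5$ is $(\alpha,-\alpha,\beta,-\beta,\gamma,-\gamma)$, where the signs $\alpha$, $\beta$ and $\gamma$ depend only on $(y_2,y_4)$, $(y_1,y_4)$ and $(y_1,y_3)$, respectively.
\end{example}

The following result is the geometric core of the paper.

\begin{theorem}\label{thm:realization}
If $I$ is a threshold ideal of $L(r,b)$, then $\chi_I$ is the chirotope of the vertices of a simplicial neighborly $2r$-polytope $P_I$ with $n$ vertices.
\end{theorem}

\begin{proof}
By Lemmas~\ref{lem:balanced} and~\ref{lem:pairing}, it suffices to find vectors in $\RR^{2r+1}$ with chirotope $\chi_I$.

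Let $I$ be defined by $F_1,\dots,F_r$, with $F$ nowhere zero on $L(r,b)$. We define strictly increasing functions $g_0,\dots,g_{2r}\colon E\to\RR$. For odd $j=2i-1$, put $g_j(x)=F_i(x-j)$ for $j\le x\le j+b$, and extend this to a strictly increasing function on $E$. For even $j$, put $g_j(x)=\varepsilon x$, where $0<(r+1)n\varepsilon<\min_\mu|F(\mu)|$. Then for every $X=\{x_0<\dots<x_{2r}\}$ we have
\begin{equation}\label{eq:sum}
\sign\sum_{j=0}^{2r}g_j(x_j)=\sign F(\mu(X))=\chi_I(X).
\end{equation}

Let $G_0=0$ and $G_{j+1}=G_j+g_j$ for $0\le j\le 2r$. For a large real number $T$, define
\[
v_x:=\Big(T^{G_{2r+1}(x)}-T^{G_0(x)},\ T^{G_1(x)},\ T^{G_2(x)},\ \dots,\ T^{G_{2r}(x)}\Big)\in\RR^{2r+1}.
\]
Expand the determinant of $v_{x_0},\dots,v_{x_{2r}}$ by linearity in the first coordinate. In the first of the two resulting determinants, move the first coordinate to the last place. This is a cycle of length $2r+1$, hence an even permutation. We obtain
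\[
\det(v_{x_0},\dots,v_{x_{2r}})=\Delta_1-\Delta_0,\qquad\text{where}\quad
\Delta_e:=\det\Big(T^{G_{j+e}(x_i)}\Big)_{0\le i,j\le 2r}.
\]

In $\Delta_e$, a permutation $\pi$ contributes $\pm T$ to the power $\sum_iG_{\pi(i)+e}(x_i)$. Suppose that $i<i'$ and $\pi(i)>\pi(i')$. The function $H=G_{\pi(i)+e}-G_{\pi(i')+e}$ is a nonempty sum of functions $g_j$, so it is strictly increasing. Exchanging $\pi(i)$ and $\pi(i')$ therefore increases the exponent, by $H(x_{i'})-H(x_i)>0$. So the identity is the only permutation with maximal exponent, and as $T\to\infty$,
\[
\Delta_e=(1+o(1))\,T^{\sum_jG_{j+e}(x_j)},\qquad\text{whence}\qquad
\frac{\Delta_1}{\Delta_0}=(1+o(1))\,T^{\sum_jg_j(x_j)}.
\]
For large $T$ both $\Delta_0$ and $\Delta_1$ are positive, and by~\eqref{eq:sum} the sign of $\Delta_1-\Delta_0$ is $\chi_I(X)$. There are finitely many sets $X$, so one value of $T$ works for all of them.
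\end{proof}

\begin{remark}\label{rmk:squeezed}
For large $T$, the vectors $(T^{G_0(x)},\dots,T^{G_{2r+1}(x)})$ have positive maximal minors, so they span the cone over a cyclic $(2r+1)$-polytope. The $v_x$ are their projections along $(1,0,\dots,0,1)$.

One can also compare $P_I$ with the cyclic $2r$-polytope. Let $Z\subseteq\{1,\dots,n-2\}$ be a union of $r$ disjoint pairs $\{z_i,z_i+1\}$ with $z_1<\dots<z_r$, and let $\nu_i=z_i-(2i-1)$. Any $x\notin Z$ occupies an even position in $Z\cup\{x\}$, and $\mu(Z\cup\{x\})$ increases from $\nu$ to $\nu+(1,\dots,1)$ as $x$ goes from $0$ to $n-1$. So $Z$, which is a facet of the cyclic polytope, fails to be a facet of $P_I$ exactly when $\nu\in I$ and $\nu+(1,\dots,1)\notin I$. The same rule defines the relative squeezed balls from which Novik and Zheng~\cite{NZ} build neighborly spheres.
\end{remark}

For an arbitrary ideal we still get an oriented matroid. This is needed only for Theorem~\ref{thm:matroids}. It is an instance of the known fact that signotopes are chirotopes~\cite{Zie93,FW01}, and we include the short proof.

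\begin{lemma}\label{lem:chirotope}
For every ideal $I$ of $L(r,b)$, the map $\chi_I$ is the chirotope of a neighborly oriented matroid of rank $2r+1$.
\end{lemma}

\begin{proof}
The map $\chi_I$ is alternating and is nonzero on all tuples of distinct elements. By~\cite[Theorem~3.6.2]{BLSWZ}, such a map is a chirotope if it satisfies the three-term Grassmann--Pl\"ucker relations. Each of these involves only values $\chi_I(S,x,y)$ for one fixed increasing $(2r-1)$-tuple $S$. So it is enough to show that $\chi_I(S,\cdot,\cdot)$ is the chirotope of a planar vector configuration on $E\setminus S$.

For $x<y$ in $E\setminus S$ put $\sigma(x,y)=\chi_I(S\cup\{x,y\})$. Replacing an element of a set by a larger one weakly increases every entry of its increasing ordering. As $I$ is an ideal, this gives
\[
\sigma(x,y)\le\sigma(x,z)\le\sigma(y,z)\qquad\text{for }x<y<z.
\]
Orient each pair $x<y$ from $x$ to $y$ if $\sigma(x,y)=1$, and from $y$ to $x$ otherwise. A directed triangle would require $\sigma(x,y)=\sigma(y,z)\ne\sigma(x,z)$, so this tournament is transitive. Hence there are reals $h_x$ with $\sigma(x,y)=\sign(h_y-h_x)$ for all $x<y$. Let $\eta_x=(-1)^{|\{s\in S\,:\,s>x\}|}$. Then $\chi_I(S,x,y)=\eta_x\eta_y\,\sigma(x,y)$ for $x<y$, which is the chirotope of the vectors $\eta_x\cdot(1,h_x)$.

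Neighborliness follows from Lemma~\ref{lem:pairing}.
\end{proof}

\subsection{Counting the polytopes}\label{sub:counting}

\begin{corollary}\label{cor:count}
For $r,b\ge1$ and $n=2r+1+b$,
\[
\nb(n,2r)\ge\tfrac12\,\tau(r,b)\qquad\text{and}\qquad\nb(n,2r)\ge b!\;\tau_0(r,b).
\]
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:rigid}, the labeled type of $P_I$ determines $\pm\chi_I$. So it is shared by at most two threshold ideals, which proves the first inequality.

Now let $I$ be anchored, and relabel the last $b$ vertices $2r+1,\dots,n-1$ of $P_I$ by a permutation $\pi$ of these labels. We recover $\pi$ and $I$ from the resulting labeled type. The type gives the relabeled chirotope up to sign, and the sign is fixed by $\chi_I(0,1,\dots,2r)=-1$. For $2r+1\le x<y\le n-1$ we have
\[
\chi_I(0,1,\dots,2r-2,x,y)=-1,
\]
because $(0,\dots,0,x-2r+1)\le(0,\dots,0,b)\in I$. Since chirotopes are alternating, these values reveal the original order of any two relabeled vertices. This determines $\pi$, then $\chi_I$, and then $I$.
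\end{proof}

Two standard observations take care of odd dimensions and of small parameters.

\begin{lemma}\label{lem:standard}
Let $r\ge1$ and $n\ge 2r+3$. Then
\begin{enumerate}
\item[(i)] $\nb(n+1,2r+1)\ge\nb(n,2r)$, and
\item[(ii)] $\nb(n,2r)\ge (n-1)!/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take a pyramid with apex $a$ over a simplicial neighborly $2r$-polytope $P$, and perturb its vertices slightly into general position. The facets of the pyramid that contain $a$ are simplices, so they remain facets. Every set of at most $r$ vertices lies in one of them. Hence the new polytope is simplicial and neighborly. The link of $a$ in its boundary is a $(2r-1)$-sphere containing $\partial P$, so it equals $\partial P$. Thus the new type determines the old one.

(ii) The circuits of the cyclic $2r$-polytope have even size and alternate in sign along the cyclic order of the vertices. So two cyclically consecutive vertices have opposite signs in every circuit containing both. Two vertices that are not consecutive split the other $n-2\ge 2r+1$ vertices into two nonempty arcs. We can pick an odd number of vertices from each arc, $2r$ in total, and this gives a circuit in which the two vertices have the same sign. By Theorem~\ref{thm:rigid}, the labeled type therefore determines the undirected cycle of labels. There are $(n-1)!/2$ such cycles.
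\end{proof}

We also need the upper bound of~\cite{GP86,Alo86} in a form that is uniform in $n$ and $d$. It follows from Warren's theorem~\cite{War68}: if $N\ge D$, then $N$ real polynomials of degree at most $\delta$ in $D$ variables take at most $(4e\delta N/D)^D$ sign patterns without zeros. Applying this to the $2N$ polynomials $f\pm\varepsilon$, for a small $\varepsilon>0$, bounds the number of all sign patterns by $(8e\delta N/D)^D$.

\begin{lemma}\label{lem:upper}
Let $n\ge d+2$, $N=\binom{n}{d+1}$ and $D=(d+1)(n-d-1)$. There are at most $N(8eN)^D$ realizable oriented matroids of rank $d+1$ on $n$ labeled elements. In particular, $\pol(n,d)\le N(8eN)^D$.
\end{lemma}

\begin{proof}
Choose a basis of the oriented matroid, in one of at most $N$ ways, and apply a linear map that turns its vectors into the standard basis. The realization then has $D$ remaining entries. The $N$ maximal minors are polynomials of degree at most $D$ in these entries. We have $N\ge D$, because each entry is a maximal minor up to sign. The signs of the minors determine the oriented matroid, and they take at most $(8eN)^D$ patterns. Finally, the oriented matroid of the vertices of a polytope determines its faces.
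\end{proof}

We can now prove the three theorems. In the proofs we write
\[
r=\floor{d/2},\qquad b=n-d-1,\qquad k=\min(r,b),\qquad l=\max(r,b).
\]
For $b\ge2$, Lemma~\ref{lem:standard}(i) shows that in both parities of $d$ we have
\begin{equation}\label{eq:parity}
\nb(n,d)\ge\nb(2r+1+b,\,2r).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Here $r\ge1$ and $b\ge2$. For the upper bound, note that $N\le\binom nd^2$, that $8e\le\binom nd^2$, and that $D\le 2d(n-d)$. So Lemma~\ref{lem:upper} gives
\[
\pol(n,d)\le N(8eN)^D\le\binom nd^{2+4D}\le\binom nd^{9d(n-d)}.
\]

For the lower bound, we have $d\le 3r$ and $n-d\le 3b$. Hence $d(n-d)\le 9kl$ and
\[
\binom nd\le\binom{3k+3l}{3k}\le(2el/k)^{3k}\le(2l/k)^{9k},
\]
so that
\begin{equation}\label{eq:compare}
d(n-d)\log\binom nd\ \le\ 81\,k^2\,l\log(2l/k).
\end{equation}
It is therefore enough to bound $\log\nb(n,d)$ below by an absolute constant times $k^2\,l\log(2l/k)$.

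If $k\ge320$, we combine~\eqref{eq:parity}, Corollary~\ref{cor:count}, Lemma~\ref{lem:symmetry} and Theorem~\ref{thm:ideals}(i):
\[
\log\nb(n,d)\ \ge\ \log\tau(k,l)-\log2\ \ge\ \frac{k^2\,l\log(2l/k)}{9600}.
\]
If $k<320$, then~\eqref{eq:parity} and Lemma~\ref{lem:standard}(ii) give $\nb(n,d)\ge(2r+b)!/2\ge(l+1)!$, since $2r+b\ge l+2$. Moreover $(l+1)!^2=\prod_{i=2}^{l+1}i\,(l+3-i)\ge(2l)^l$. Thus
\[
\log\nb(n,d)\ \ge\ \frac l2\log(2l)\ \ge\ \frac{k^2\,l\log(2l/k)}{2\cdot320^2}.
\]

For the last assertion, the lower bound with $d=\floor{n/2}$ is $2^{\Omega(n^3)}$. In the other direction, Lemma~\ref{lem:upper} with $N\le2^n$ and $D\le n^2/4$ gives at most $2^{n^3/4+O(n^2)}$ polytopes in each of the fewer than $n$ possible dimensions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
(i) If $n/d\to\infty$, then eventually $k=r$ and $l=b=(1-o(1))n$, and $\log(l/k)=(1+o(1))\log(n/d)$. By~\eqref{eq:parity} and Corollary~\ref{cor:count} we have $\nb(n,d)\ge b!\,\tau_0(r,b)$, and Theorem~\ref{thm:ideals}(ii) gives the bound. For fixed $d$, both $b!$ and $(n/d)^n$ are $(n!)^{1+o(1)}$, and $1+(r-1)(r-2)=r^2-3r+3$.

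(ii) If $n/b\to\infty$, then eventually $k=b$ and $l=r=(1-o(1))n/2$, and $\log(l/k)=(1+o(1))\log(n/b)$. By~\eqref{eq:parity}, Corollary~\ref{cor:count} and Lemma~\ref{lem:symmetry},
\[
\nb(n,d)\ge\tfrac12\tau(b,r)\ge\tfrac12\tau_0(b,r),
\]
and Theorem~\ref{thm:ideals}(ii) applies again.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:matroids}]
The sum $\mu_1+\dots+\mu_r$ takes $rb+1$ values on $L(r,b)$, and each of its level sets is an antichain. So $L(r,b)$ has an antichain of size at least $\alpha:=\binom{r+b}{r}/(rb+1)$. Different subsets of an antichain generate different ideals. By Lemma~\ref{lem:chirotope} we obtain at least $2^{\alpha}$ chirotopes of neighborly oriented matroids, and hence at least $2^{\alpha-1}$ neighborly oriented matroids.

Suppose that $k\ge3$ and $n\to\infty$, so that $l\to\infty$. By Lemma~\ref{lem:upper} and~\eqref{eq:compare}, with $d=2r$, the logarithm of the number of realizable oriented matroids is $O(k^2\,l\log l)$. If $3\le k\le5$, this is $O(l\log l)$, while $\alpha=\Omega(l^2)$. If $k\ge6$, it is $O(l^3\log l)$, while $\alpha\ge\binom{l+6}{6}/(l^2+1)=\Omega(l^4)$. In both cases it is $o(\alpha)$, so the proportion of realizable ones tends to zero.
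\end{proof}

\end{document}
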